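\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath}

\def\p{{\mathbb P}}
\def\aff{{\mathbb A}}
\def\zz{{\mathbb Z}}
\def\oc{{\mathcal O}}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\I{\mathcal I}
\def\m{\mathfrak m}
\def\pp{\mathfrak p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem*{df}{Definition}
\newtheorem*{dfs}{Definitions}

\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{nota}{Notation}
\newtheorem{ex}{Example}

\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Rank-2 bundles on a punctured spectrum]{On rank-2 bundles on the punctured spectrum of a regular local ring of dimension seven}
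\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every positive characteristic there is a non-trivial vector bundle of rank 2 on the punctured spectrum of $k[[x_1,\ldots,x_7]]$. As a consequence, this ring contains a prime ideal of height 2 which defines an isolated singularity and is not a complete intersection.
\end{abstract}
\maketitle

\section*{Introduction}

Hartshorne conjectured in \cite{har} that rank-2 vector bundles on $\p^n$ split for $n\geq 7$ and, more generally, that smooth subvarieties of small codimension are complete intersections. These problems have a local form. The pull-back of a non-split bundle on $\p^n$ is a non-trivial bundle on the punctured spectrum of $k[[x_0,\ldots,x_n]]$. One is thus led to ask for which $d$ the punctured spectrum of a regular local ring of dimension $d$ carries a non-trivial rank-2 bundle (see \cite{hor} and \cite{eg} for this point of view). Equivalently, one looks for a non-free reflexive module of rank 2 which is free at every non-maximal prime.

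The examples of largest dimension that we know from the literature come from projective space. For $d=5$ there are the Horrocks--Mumford bundle \cite{hm} and, in positive characteristic, the bundles of Mohan Kumar \cite{mk}. For $d=6$ there are Tango's bundle \cite{tan} and those of Mohan Kumar, Peterson and Rao \cite{kpr}, all of them in characteristic 2. We are not aware of any earlier example with $d\geq 7$, over any field. In this paper we take that step.

\begin{thm*}
Let $k$ be an algebraically closed field of characteristic $p>0$. There exists a non-trivial rank-$2$ vector bundle on the punctured spectrum of $k[[x_1,\ldots,x_7]]$.
\end{thm*}

The local conjecture \cite[Conjecture 5.1]{har} predicts that an isolated singularity of large dimension $r$, in a regular local ring of dimension $d$, is a complete intersection. De Jong \cite{dj} observed that the inequality printed there already fails for $(d,r)=(6,4)$, and that the one matching the projective conjecture is $r>(2d+1)/3$. The cones over $G(1,4)$ and over the spinor variety show that equality cannot be allowed in codimensions 3 and 5. Our theorem gives an example with $(d,r)=(7,5)$, so in positive characteristic the same holds in codimension 2.

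Our construction is not graded, and we do not obtain a bundle on $\p^6$. It does not decide Hartshorne's conjecture on $\p^n$ or the local problem for $d\geq 8$.

The paper has three sections. The first one collects some standard facts on punctured spectra. In Section 2 we produce rank-2 bundles over rings $R[[X,Y]]$ from families of infinitesimal subgroups of the plane, and we exhibit such a family over a particular complete intersection $R$ of dimension 5. In Section 3 we show that a free variable can be traded for an equation without losing the bundle. Doing so four times removes all the equations of $R$ and proves the theorem.

Several ingredients have a history. The use of Frobenius to pass from a hypersurface to a thickening of it, and from there to the ambient space, comes from \cite{mk} and \cite{kpr}. Our Lemma \ref{approx} is an approximation argument in the style of Elkik \cite{elk}. Proposition \ref{serre} combines Serre's construction \cite{ser} with the standard finite group scheme attached to a $p$-linear map (see \cite{dri}). Using Frobenius to reduce the number of set-theoretic equations goes back to \cite{cn} and \cite{har2}.

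\section{Preliminaries}

\begin{nota}
Throughout the paper $k$ is an algebraically closed field of characteristic $p>0$, and all rings are Noetherian. For a local ring $A$ we write $\m_A$ for its maximal ideal and $U_A=\Spec A\setminus\{\m_A\}$ for its punctured spectrum. The absolute Frobenius morphism is denoted by $\Fr$. For two vectors $u=(u_1,u_2)$ and $v=(v_1,v_2)$ we put $[u,v]=u_1v_2-u_2v_1$. Any three vectors satisfy
\begin{equation}\label{cramer}
[u,x]\,v=[v,x]\,u+[u,v]\,x.
\end{equation}
\end{nota}

\begin{dfs}
A {\em bundle over $A$} is a locally free sheaf $\E$ of constant finite rank on $U_A$. It is {\em trivial} if it is free.\\
If $A$ has characteristic $p$, we say that $\E$ is {\em essential} if $(\Fr^e)^*\E$ is non-trivial for every $e\geq 0$.
\end{dfs}

If $A$ is Cohen--Macaulay of dimension $d\geq 2$, then $\hh^0(U_A,\oc)=A$ and $\hh^i(U_A,\oc)=0$ for $1\leq i\leq d-2$. We will also need the following known results.

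\begin{thm}\label{horrocks}
A bundle $\E$ over a regular local ring $A$ of dimension $d\geq 2$ is trivial if and only if $\hh^i(U_A,\E)=0$ for $1\leq i\leq d-2$.
\end{thm}
\begin{proof}
See \cite{hor}.
\end{proof}

\begin{thm}\label{lef}
Let $A$ be a complete Cohen--Macaulay local ring of dimension $d\geq 4$ and let $t\in\m_A$ be a non-zero-divisor. If the restriction to $U_{A/t}$ of a bundle $\E$ over $A$ is trivial, then $\E$ is trivial.
\end{thm}
\begin{proof}
Let $M$ be a finite module extending $\E$. By local duality $\hh^1(U_A,\E)=\hh^2_{\m_A}(M)$ is dual to $\Ext^{d-2}_A(M,\omega_A)$, so it has finite length. Since $\hh^1(U_{A/t},\oc)=0$, multiplication by $t$ is surjective on it, and hence it vanishes. Therefore a basis of the restriction lifts to sections of $\E$.

If these sections were dependent somewhere, they would be dependent along a closed subset of $U_A$ whose closure has dimension at least $d-1$. Such a subset meets $U_{A/t}$, which is absurd.
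\end{proof}

\begin{thm}\label{koszul}
Let $I=(f_1,f_2)$ be an ideal of grade $2$ in a ring $B$ and let $V=\Spec B\setminus V(I)$. The class of the Koszul extension
\[
0\longrightarrow\oc_V\xrightarrow{(f_2,-f_1)}\oc_V^{\oplus 2}\longrightarrow\oc_V\longrightarrow 0
\]
generates the submodule of $\hh^1(V,\oc)=\hh^2_I(B)$ annihilated by $I$.
\end{thm}
\begin{proof}
As $\hh^0_I(B)=\hh^1_I(B)=0$, this submodule is $\Ext^2_B(B/I,B)$, which is computed by the Koszul resolution.
\end{proof}

\section{Examples}

Let $R$ be a complete Cohen--Macaulay local $k$-algebra with residue field $k$ and $\dim R\geq 2$. Let $\bar R=R_{\rm red}$ and let $z\in\m_R$ be a non-zero-divisor, so that $\bar R\subset\bar R[1/z]$. On the free $\bar R[1/z]$-module with basis $e_0,\ldots,e_{N-1}$ consider the $p$-linear map
\[
F\Big(\sum a_ie_i\Big)=\sum a_i^pe_{i+1},\qquad e_N=0.
\]
To two vectors $\xi_1,\xi_2$ we attach the $2N\times N$ matrix with rows $F^a\xi_i$, for $0\leq a<N$ and $i=1,2$. For $0\leq j\leq N$ we denote by $\Delta_j$ its minor given by the rows
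\begin{equation}\label{basis}
F^a\xi_1\quad(0\leq a<j),\qquad F^a\xi_2\quad(0\leq a<N-j).
\end{equation}

\begin{df}
We say that $(\xi_1,\xi_2)$ is an {\em admissible pair over $R$} if\\
i) all the $N\times N$ minors of this matrix belong to $\m_{\bar R}$;\\
ii) $\Delta_0,\ldots,\Delta_N$ have no common zero on $U_{\bar R}$.
\end{df}

We will see in Proposition \ref{serre} that such a pair gives an essential rank-2 bundle over $R[[X,Y]]$. The first two examples only illustrate the definition. The third is the one used in the main theorem.

\begin{ex}\label{plane}
Let $R=k[[u_1,u_2]]$ and $N=1$. The pair $\xi_i=u_ie_0$ is admissible.
\end{ex}

\begin{ex}\label{hyp}
Let $R=k[[u_1,u_2,x_1,x_2,z]]/([u,x]-z^{p+1})$ and $N=3$, and put $\xi_i=u_ie_0+z^{-1}x_ie_1$. Up to sign the non-zero minors are
\[
x_i^p,\qquad z^pu_i^{p^2},\qquad z^{p^2}u_i,\qquad u_iu_j^pu_l^{p^2},
\]
and the $\Delta_j$ are powers of $u_2,x_2,x_1,u_1$. Hence the pair is admissible.
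\end{ex}

\begin{ex}\label{main}
Let us put
\[
q=p^2,\qquad m=(q+1)^2,\qquad \ell=m-q,\qquad \nu=q^3.
\]
Note that $\nu$ is a power of $p$ and $\nu>m$. Since $k$ is algebraically closed, we can choose a factorization
\[
\tau^m-y^m=P(\tau,y)\,B(\tau,y),
\]
where $P$ and $B$ are homogeneous, monic in $\tau$, and of degrees $\ell$ and $q$ respectively. The constant $\kappa=P(0,1)$ is non-zero.

We work with nine variables: three vectors $u,v,x$ with two coordinates each, and three scalars $z,\tau,s$. From now on $y$ stands for $s^{\nu-1}z$. We have $P\equiv\tau^\ell$ modulo $z$, so that $P^\nu\equiv\tau^{\nu\ell}$ modulo $z^\nu$. Thus there is a polynomial $h\in k[z,\tau,s]$ with
\begin{equation}\label{h}
P^\nu=\tau^{\nu\ell}+hz^m.
\end{equation}
We define two polynomials $g_1,g_2$ and a vector of polynomials $G=(G_1,G_2)$ by
\begin{align*}
g_1&=[u,x]-z^m,\\
g_2&=[u,v]-\tau^{\nu\ell},\\
G&=s^{m\nu}u+B\cdot(v+hx)+[v,x]^{\nu-1}x,
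\end{align*}
and we let
\[
R=k[[u,v,x,z,\tau,s]]/(g_1,g_2,G_1,G_2).
\]
Finally we put
\[
\sigma=\kappa s^{m+(\nu-1)\ell},\qquad \lambda=\sigma/z^q,\qquad K=(p+q)(q+1),
\]
and we consider, for $N=6$, the pair
\begin{equation}\label{pair}
\xi_i=u_i\,e_0+z^{-q-1}x_i\,e_2+\lambda^Kz^{-m}x_i\,e_5,\qquad i=1,2.
\end{equation}
\end{ex}

The next two lemmas show that this is indeed an example.

\begin{lem}\label{ci}
The ring $R$ of Example \ref{main} is a complete intersection of dimension $5$, and $z$ is a non-zero-divisor in it. Moreover $\tau=0$ in $\bar R$ and $v=\lambda u$ over $\bar R[1/z]$.
\end{lem}
\begin{proof}
Let $Z\subset\aff^9$ be the zero set of $g_1,g_2,G_1,G_2$. It contains the origin. Put $v'=v+hx$ and $D=[v,x]=[v',x]$. Modulo $g_1$ and $g_2$ we have $[u,v']=P^\nu$ by (\ref{h}), and therefore
\begin{align*}
[G,v']&=s^{m\nu}P^\nu-D^\nu=(s^mP-D)^\nu,\\
[G,x]&=s^my^m+BD,\\
[u,G]&=BP^\nu+D^{\nu-1}z^m.
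\end{align*}
Let us take a point of $Z$. The first identity gives $D=s^mP$. The second one then reads $0=s^m(y^m+BP)=s^m\tau^m$. If $s=0$, then $y=D=0$ and the third identity gives $\tau^{q+\nu\ell}=0$. So $\tau=0$ in all cases, and on $Z$ we get
\[
[u,v]=0,\qquad [u,x]=z^m,\qquad [v,x]=\kappa s^my^\ell=\sigma z^\ell.
\]
By (\ref{cramer}) it follows that $z^mv=\sigma z^\ell u$, that is, $v=\lambda u$ where $z\neq 0$.

In particular a point of $Z\cap\{z\neq0\}$ is determined by $(u,x,z,s)$, and these six coordinates satisfy $g_1=0$. Hence this set has dimension at most 5.

On $Z\cap\{z=0\}$ we have $\tau=y=0$. Thus $B=0$, the three brackets vanish, and $G=s^{m\nu}u$. Therefore either $s=0$ and the $2\times3$ matrix $(u,v,x)$ has rank at most one, or $u=0$ and $[v,x]=0$, with $s$ arbitrary. Both loci have dimension 4.

Every component of $Z$ has dimension at least 5. We conclude that $g_1,g_2,G_1,G_2$ is a regular sequence at the origin and that $\dim R/z<\dim R=5$. As $R$ is Cohen--Macaulay, $z$ is a non-zero-divisor.
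\end{proof}

\begin{lem}\label{adm}
The pair {\rm(\ref{pair})} is admissible.
\end{lem}
\begin{proof}
Put $w=z^{-q-1}x$ and $\delta=[u,w]=z^{q(q+1)}$. We call the row $F^a\xi_i$, or the column $e_a$, even or odd according to the parity of $a$. The even rows and the even columns form the $6\times3$ matrix $T$ with rows
\[
(u_i,\ w_i,\ 0),\qquad(0,\ u_i^q,\ w_i^q),\qquad(0,\ 0,\ u_i^{q^2}),\qquad i=1,2.
\]
The odd rows and the odd columns form the matrix obtained by raising the entries of $T$ to the $p$-th power. The only other non-zero entries are those of $\xi_1$ and $\xi_2$ in the column $e_5$.

Up to sign, the non-zero $3\times 3$ minors of $T$ are
\begin{equation}\label{three}
\delta w_i^q=x_i^q,\qquad \delta u_i^{q^2},\qquad \delta^qu_i,\qquad u_iu_j^qu_l^{q^2},
\end{equation}
and the non-zero $2\times2$ minors $\theta$ of its first two columns are $\delta$ and $u_iu_j^q$. By Lemma \ref{ci},
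\begin{equation}\label{two}
\lambda^{q+1}\delta=\sigma^{q+1},\qquad \lambda^{q+1}u_iu_j^q=v_iv_j^q.
\end{equation}

Let us take a non-zero $6\times6$ minor of the whole matrix. The odd rows are supported on three columns, and the columns $e_1,e_3$ are met by no even row. So the minor contains either three or two odd rows.
\begin{enumerate}
\item[{\bf i)}] With three odd rows the minor is block triangular. It equals $\pm\mu_1\mu_2^p$, with $\mu_1,\mu_2$ in the list (\ref{three}).
\item[{\bf ii)}] With two odd rows, expansion along the columns $e_1,e_3$ gives a factor $\theta_1^p$. Among the even rows only $\xi_1,\xi_2$ meet the columns $e_0,e_5$. Hence both must occur, and they give the factor $\lambda^Kz^{-m}[u,x]=\lambda^K$. The two remaining rows and the columns $e_2,e_4$ give a factor $\theta_2^q$. Here $\theta_1,\theta_2$ are $2\times 2$ minors as above. Thus the minor is
\[
\pm\lambda^K\theta_1^p\theta_2^q=\pm(\lambda^{q+1}\theta_1)^p(\lambda^{q+1}\theta_2)^q.
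\]
\end{enumerate}
By (\ref{three}) and (\ref{two}) all these minors belong to $\m_{\bar R}$. The same computation shows that, up to sign, $\Delta_0,\ldots,\Delta_6$ are
\[
u_2^{(1+q+q^2)(1+p)},\quad v_2^K,\quad x_2^{q(1+p)},\quad \sigma^K,\quad x_1^{q(1+p)},\quad v_1^K,\quad u_1^{(1+q+q^2)(1+p)}.
\]
A prime of $\bar R$ containing them contains the coordinates of $u,v,x$, as well as $s$. Since $z^m=[u,x]$ and $\tau=0$, it is the maximal ideal.
\end{proof}

We close the section with the passage from pairs to bundles.

\begin{prop}\label{serre}
If there is an admissible pair over $R$, then there is an essential rank-$2$ bundle over $R[[X,Y]]$.
\end{prop}
\begin{proof}
We proceed in four steps.

\smallskip
{\em Step 1: a bundle with a $p$-linear map.} The $N\times N$ minors are functions without common zeros on $U_{\bar R}$, so they define a morphism to a projective space. On the dense open set $z\neq0$ it factors through the Grassmannian of rank-$N$ quotients of $k^{2N}$. Since $U_{\bar R}$ is reduced, it does so everywhere. We get a locally free quotient $\oc^{\oplus 2N}\to\M$ of rank $N$, together with a trivialization of $\det\M$ in which the Pl\"ucker coordinates are the given minors.

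Consider the $p$-linear map of $\oc^{\oplus 2N}$ which sends the basis vector of index $(a,i)$ to that of index $(a+1,i)$, or to zero if $a=N-1$. It preserves the kernel of $\oc^{\oplus2N}\to\M$ where $z\neq0$, and hence everywhere. Therefore $F,\xi_1,\xi_2$ extend to $\M$, and $F^N=0$.

For large $e$, the $p^e$-th power map of $R$ factors through a homomorphism $\bar R\to R$. We pull back all these data along it and keep the same notation. The minors are replaced by their $p^e$-th powers. Thus we have data on $U=U_R$ with the following properties: the determinant of any $N$ of the sections $F^a\xi_i$ belongs to $\m_R$, and $U$ is covered by the open sets $U_j$ on which (\ref{basis}) is a basis of $\M$.

\smallskip
{\em Step 2: a family of finite subschemes of the plane.} Let $\A$ be the quotient of $\Sym\M$ by the relations $b^p=Fb$, for all local sections $b$ of $\M$. It is enough to impose them on a local basis $b_1,\ldots,b_N$. Hence $\A$ is locally free, with basis the monomials in the $b_i$ having all exponents smaller than $p$. For the filtration by degree, the associated graded ring is $\Sym\M/(b_1^p,\ldots,b_N^p)$.

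The top graded piece is the line bundle spanned by $(b_1\cdots b_N)^{p-1}$. It is $(\det\M)^{\otimes(p-1)}$, because a character of $GL_N$ is determined by its restriction to the scalars. Using the trivialization of $\det\M$, the projection onto this piece becomes a linear form
\[
\rho:\A\longrightarrow\oc_U.
\]
The pairing $\rho(ab)$ is perfect, since it is triangular with respect to the filtration and perfect on the graded ring. So $\rho$ is a free generator of the $\A$-module $\A^\vee$.

The map $\oc_U[X,Y]\to\A$ given by $X\mapsto\xi_1$ and $Y\mapsto\xi_2$ sends $X^{p^a}$ to $F^a\xi_1$ and $Y^{p^a}$ to $F^a\xi_2$. It is therefore surjective, and it kills $X^{p^N}$ and $Y^{p^N}$. On $U_j$ we can present $\A$ by means of the basis (\ref{basis}) and eliminate the generators $F^a\xi_i$ with $a>0$. This shows that the kernel is generated by two polynomials
\[
f_1=X^{p^j}-L_1,\qquad f_2=Y^{p^{N-j}}-L_2,
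\]
where $L_1,L_2$ are linear combinations of the $X^{p^a}$ with $a<j$ and the $Y^{p^a}$ with $a<N-j$. In particular $(f_1,f_2)$ and $(X,Y)$ have the same radical.

\smallskip
{\em Step 3: the bundle.} Put $C=R[[X,Y]]$ and $V=\Spec C\setminus V(X,Y)$. Then
\[
H=\hh^1(V,\oc)=\bigoplus_{a,b\geq0}R\,X^{-a-1}Y^{-b-1}.
\]
Since $\hh^0(U,\oc)=R$, the finite sum
\[
\Phi=\sum_{a,b\geq 0}\rho(\xi_1^a\xi_2^b)\,X^{-a-1}Y^{-b-1}
\]
is an element of $H$. It defines an extension
\begin{equation}\label{ext}
0\longrightarrow\oc_V\stackrel{\eta}\longrightarrow\E_V\longrightarrow\oc_V\longrightarrow0.
\end{equation}
Let $\E$ be the direct image of $\E_V$ on $U_C$. We claim that $\E$ is locally free of rank 2 and that its section $\eta$ vanishes along $U=U_C\setminus V$.

Take $f\in\m_R$ such that $\Spec R_f$ is contained in some $U_j$. We can identify $H_f$ with the module of $R_f$-linear forms on $R_f[X,Y]$ which vanish on a power of $(X,Y)$. The submodule annihilated by $(f_1,f_2)$ is then the dual of $C_f/(f_1,f_2)$, and by Step 2 it is freely generated by $\Phi$ over this ring. The ideal $(f_1,f_2)C_f$ has grade 2, so by Theorem \ref{koszul} the Koszul class generates the same submodule.

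The two classes therefore differ by a function which is invertible near $\Spec R_f$. On a neighbourhood of $\Spec R_f$, minus $V(X,Y)$, the bundle $\E_V$ is thus trivial and $\eta$ is a unit times $(f_2,-f_1)$. As $X,Y$ is a regular sequence, the direct image of $\oc_V$ is $\oc_{U_C}$. This proves the claim.

\smallskip
{\em Step 4: $\E$ is essential.} Let us first see that the coefficients of $\Phi$ belong to $\m_R$. Choose a local homomorphism from $R$ to a discrete valuation ring $O$ whose generic point maps to $U$. In the fibre of $\M$ at this generic point, the $O$-module spanned by the $F^a\xi_i$ is stable under $F$. It has a basis consisting of $N$ of these vectors, and the determinant $\Delta$ of this basis belongs to $\m_O$. Each $\xi_1^a\xi_2^b$ is an $O$-linear combination of monomials in this basis with exponents smaller than $p$. Hence $\rho(\xi_1^a\xi_2^b)$ maps into $\Delta^{p-1}O$, and it is not a unit of $R$.

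It follows that (\ref{ext}) splits on the punctured spectrum $\Pi\subset V$ of $C/\m_RC=k[[X,Y]]$. Suppose now that $(\Fr^e)^*\E$ is trivial. Then $(\Fr^e)^*\eta$ is a pair of elements of $\hh^0(U_C,\oc)=C$. They belong to $\m_C$, since they vanish on $U$. On the other hand $(\Fr^e)^*\eta$ has a retraction on $\Pi$, so they generate the unit ideal of $\hh^0(\Pi,\oc)=k[[X,Y]]$. This is a contradiction.
\end{proof}

\section{Construction}

Example \ref{main} gives a bundle over a singular ring of dimension 7. In this section we move it to a regular ring. We begin by showing that a bundle survives a sufficiently small perturbation of the ring. No assumption on the characteristic is needed for this.

\begin{lem}\label{approx}
Let $A$ be a local ring, $t\in\m_A$ a non-zero-divisor and $\E$ a bundle of rank $r$ over $A$. The following holds for every large enough $N$. Suppose that $A'$ is a complete local ring, $t'\in\m_{A'}$ is a non-zero-divisor, and there is an isomorphism $A/t^N\cong A'/t'^N$ sending $t$ to $t'$. Then there is a bundle $\E'$ of rank $r$ over $A'$ such that $\E'$ and $\E$ have isomorphic restrictions to $U_{A'/t'}=U_{A/t}$.
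\end{lem}
\begin{proof}
We write $t$ also for $t'$. Let $M$ be a finite $A$-module without $t$-torsion which extends $\E$, and choose a surjection $\pi:A^n\to M$. Since $M_t$ is projective, there are $c\geq1$ and $\iota:M\to A^n$ with $\pi\iota=t^c$. The matrix $E=\iota\pi$ satisfies
\[
E^2=t^cE,\qquad M=A^n/\ker E.
\]
The idempotent $t^{-c}E$ has rank $r$ over $A_t$, so that $\wedge^{r+1}E=0$ and $\tr\wedge^rE=t^{rc}$. We will show that any $N>(r+3)c$ works. Put $L=N-2c>(r+1)c$.

Lift $E$ modulo $t^N$ to a matrix $E_0$ over $A'$, and let $\epsilon=t^{-c}E_0$. The matrix $\delta=\epsilon^2-\epsilon$ has entries in $t^LA'$ and commutes with $\epsilon$. There is a unique series $\psi\in T\zz[[T]]$ with $\psi-\psi^2=T/(1+4T)$. Since $(1-2\epsilon)^2=1+4\delta$, the matrix
\[
\epsilon'=\epsilon+(1-2\epsilon)\psi(\delta)
\]
is idempotent. Moreover $E'=t^c\epsilon'$ has entries in $A'$, and
\[
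E'^2=t^cE',\qquad E'\equiv E\pmod{t^L}.
\]
We set $M'=A'^n/\ker E'$.

The idempotent matrix $\wedge^{r+1}\epsilon'$ has entries in $t^{L-(r+1)c}A'\subset\m_{A'}$, so it is zero. Likewise $\tr\wedge^r\epsilon'\in1+tA'$ is a unit. Hence $\epsilon'$ has rank $r$ at every point of $\Spec A'_t$, and $M'_t$ is projective of rank $r$.

Next we claim that $M'/tM'\cong M/tM$. Take $a\in\ker E$ and lift it modulo $t^L$ to $a'\in A'^n$. Then $E'a'=t^Lb$ for some $b\in A'^n$. Applying $E'$ and dividing by $t^c$ we find that $a'-t^{L-c}b\in\ker E'$. Thus the image of $\ker E$ in $(A/t)^n$ is contained in that of $\ker E'$. The opposite inclusion follows by symmetry, and this proves the claim.

Finally let $\pp\in U_{A'}$ contain $t$. By the claim and Nakayama's lemma there is a surjection $(A'_\pp)^r\to M'_\pp$. After inverting $t$ it becomes a surjection between projective modules of rank $r$, hence an isomorphism. As $t$ is a non-zero-divisor, it is injective. Therefore $M'$ defines the required bundle.
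\end{proof}

In characteristic $p$ this allows us to trade a variable for an equation.

\begin{prop}\label{trade}
Let $S$ be a complete Cohen--Macaulay local ring of characteristic $p$ and dimension at least $4$, and let $g\in\m_S$ be a non-zero-divisor. If there is an essential bundle of rank $r$ over $(S/g)[[t]]$, then there is one over $S$.
\end{prop}
\begin{proof}
Let $\E$ be the given bundle over $A=(S/g)[[t]]$. For a large power $Q$ of $p$ consider
\[
A'=S[t]/(t^Q-g).
\]
This is a complete local ring, free over $S$, in which $t$ is a non-zero-divisor. Moreover
\[
A'/t^Q=(S/g)[t]/t^Q=A/t^Q.
\]
Lemma \ref{approx} gives a bundle $\E'$ over $A'$ which agrees with $\E$ on $t=0$. If $(\Fr^e)^*\E'$ were trivial, then $(\Fr^e)^*\E$ would be trivial on $t=0$, and hence trivial by Theorem \ref{lef}. So $\E'$ is essential.

The $Q$-th power map of $A'$ factors as $A'\to S\subset A'$, and the first arrow induces a morphism $U_S\to U_{A'}$. Let $\E''$ be the pull-back of $\E'$ to $U_S$. The pull-back of $(\Fr^e)^*\E''$ to $U_{A'}$ is a Frobenius pull-back of $\E'$, so it is non-trivial. Hence $\E''$ is essential.
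\end{proof}

\begin{thm}\label{seven}
There exists an essential, and in particular non-trivial, rank-$2$ vector bundle on the punctured spectrum of $k[[x_1,\ldots,x_7]]$.
\end{thm}
\begin{proof}
With the notation of Example \ref{main}, let us consider the rings
\begin{align*}
S_0&=k[[u,v,x,z,\tau,s,X,Y]]/(g_1,g_2,G_1,G_2),\\
S_1&=k[[u,v,x,z,\tau,s,X]]/(g_1,g_2,G_1),\\
S_2&=k[[u,v,x,z,\tau,s]]/(g_1,g_2),\\
S_3&=k[[u,v,x,z,\tau]]/(g_1),\\
S_4&=k[[u,v,x,z]].
\end{align*}
By Lemma \ref{ci}, $g_1,g_2,G_1,G_2$ is a regular sequence, so all of them are complete intersections of dimension 7. The variables $X,Y$ occur in no equation, $s$ occurs neither in $g_1$ nor in $g_2$, and $\tau$ does not occur in $g_1$. Therefore
\begin{gather*}
S_0=(S_1/G_2)[[Y]],\qquad S_1=(S_2/G_1)[[X]],\\
S_2=(S_3/g_2)[[s]],\qquad S_3=(S_4/g_1)[[\tau]].
\end{gather*}
By Lemma \ref{adm} and Proposition \ref{serre} there is an essential rank-2 bundle over $S_0=R[[X,Y]]$. Applying Proposition \ref{trade} four times we get one over $S_4$, which is a power series ring in seven variables.
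\end{proof}

\begin{rem}
The argument does not apply to an arbitrary complete intersection: after each step we need a variable which occurs in none of the remaining equations. This is the purpose of (\ref{h}). The computation in Lemma \ref{ci} needs the relation $[u,v']=P^\nu$, which involves $s$. The substitution $v'=v+hx$ turns it into $g_2=0$, which does not.
\end{rem}

The theorem extends to other rings of the same dimension. Below $W(k)$ denotes the ring of Witt vectors.

\begin{cor}
There is a non-trivial rank-$2$ bundle over each of the following rings:\\
i) any complete Cohen--Macaulay local $k$-algebra of dimension $7$;\\
ii) the regular local ring $W(k)[[x_1,\ldots,x_7]]/(p-x_7^N)$, for $N$ large enough.
\end{cor}
\begin{proof}
Let $\E$ be the bundle over $A=k[[x_1,\ldots,x_7]]$ given by Theorem \ref{seven}.

For a ring $A'$ as in i), a system of parameters gives a faithfully flat map $A\to A'$, under which $U_{A'}$ is the preimage of $U_A$. By Theorem \ref{horrocks} we have $\hh^i(U_A,\E)\neq0$ for some $1\leq i\leq5$. By flat base change the same holds for the pull-back of $\E$, which is therefore non-trivial.

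For ii) we apply Lemma \ref{approx} with $t=x_7$. The resulting bundle is non-trivial because, by Theorem \ref{lef}, the restriction of $\E$ to $x_7=0$ is non-trivial.
\end{proof}

We conclude with the consequence for the local form of Hartshorne's conjecture announced in the introduction.

\begin{cor}
The ring $A=k[[x_1,\ldots,x_7]]$ contains a prime ideal $\pp$ of height $2$ such that $A/\pp$ is an isolated singularity of dimension $5$ and is not a complete intersection.
\end{cor}
\begin{proof}
Let $\E$ be as in Theorem \ref{seven}. Take finitely many sections generating $\E$, together with their products by $x_1,\ldots,x_7$, and call them $\eta_1,\ldots,\eta_n$. For $w\in\aff^n$ put $\eta_w=\sum w_i\eta_i$.

Let $\Sigma\subset U_A\times\aff^n$ be the closed set where $\eta_w$ vanishes and its $2\times7$ Jacobian matrix, computed in a local frame of $\E$, has rank at most one. At each point of $U_A$ the value and the first derivatives of $\eta_w$ depend surjectively on $w$. Hence $\Sigma$ has codimension $2+6=8$ in every fibre over $U_A$. The closed fibre of $\Spec A[w]\to\Spec A$ has codimension 7, so it is not contained in the closure $\overline\Sigma$.

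Choose $w\in k^n$ such that $(\m_A,w)\notin\overline\Sigma$. Then $\overline\Sigma$ meets the local scheme $\Spec A\times\{w\}$ in a closed set missing the closed point, that is, in the empty set. So the zero scheme $Z\subset U_A$ of $\eta_w$ is regular of pure codimension 2. Since $A$ is factorial, $\det\E$ is trivial and we get an exact sequence
\begin{equation}\label{zero}
0\longrightarrow\oc\longrightarrow\E\longrightarrow\I_Z\longrightarrow0.
\end{equation}
The scheme $Z$ is not empty, because $\hh^1(U_A,\oc)=0$ and $\E$ is non-trivial. By Serre's dimension inequality \cite[Chapter V]{ser2}, two components of $Z$ would meet in codimension at most 4, hence in $U_A$. As $Z$ is regular, it is therefore irreducible. Let $\pp$ be its prime ideal.

Suppose that $\pp$ is generated by two elements. Since $\hh^1(U_A,\oc)=0$, the group $\Ext^1(\I_Z,\oc)$ injects into the sections of $\mathcal Ext^1(\I_Z,\oc)$. The Koszul extension identifies this sheaf with $\oc_Z$, and $\hh^0(Z,\oc_Z)=A/\pp$. As $\E$ is locally free, the class of (\ref{zero}) vanishes nowhere on $Z$. It is thus a unit of $A$ times the Koszul class. Then $\E$ is trivial, a contradiction.
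\end{proof}

\end{document}
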